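\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[The stable module category and the $p$-rank]%
{Generating the stable module category and the $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80 (primary), 20C20, 20D15, 16E10 (secondary)}
\keywords{Rouquier dimension, stable module category, $p$-rank, Ghost Lemma}

\newcommand{\Db}[1]{\mathbf{D}^{\rm b}(\operatorname{mod}#1)}
\newcommand{\stmod}{\operatorname{\underline{mod}}}
\newcommand{\thick}[2]{\langle{#2}\rangle_{#1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

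\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{set}[thm]{Setup}

\begin{document}

\begin{abstract}
We show that the Rouquier dimensions of the bounded derived category and of the stable module category of a finite group are bounded by a function of its $p$-rank. This function depends neither on the order of the group nor on the characteristic $p$. We also show that it cannot be linear: the dimension may be quadratic in the $p$-rank.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec.intro}

Bondal and Van den Bergh \cite{BvdB} proposed counting the cones needed to build a triangulated category from one object. Rouquier \cite{Rou} made this count into a numerical invariant.

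\begin{defn}[\cite{BvdB,Rou}]
Let $T$ be an object of a triangulated category $\T$. Write $\thick{1}{T}$ for the class of summands of finite sums of shifts of $T$. Write $\thick{n+1}{T}$ for the class of summands of extensions of an object of $\thick{1}{T}$ by an object of $\thick{n}{T}$. The \emph{dimension} $\dim\T$ is the least $n$ such that $\T=\thick{n+1}{T}$ for some $T$.
\end{defn}

Oppermann and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{OS} proved that, over a noetherian algebra, every proper thick subcategory of the bounded derived category which contains the perfect complexes has infinite dimension. For a group algebra $kG$ the whole category has finite dimension, and we ask which feature of $G$ controls this number.

Let $k$ have characteristic $p$, let $P$ be a Sylow $p$-subgroup of $G$, and let $r$ be the \emph{$p$-rank} of $G$, the largest rank of an elementary abelian $p$-subgroup. Writing $\stmod kG$ for the stable module category and $\ell\ell$ for Loewy length, one knows that
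\begin{equation}\label{eq.known}
r-1\;\le\;\dim\stmod kG\;\le\;\dim\Db{kG}\;\le\;\ell\ell(kP)-1 .
\end{equation}
The lower bound is due to Rouquier \cite{Rou2} for $p=2$ and to Oppermann \cite{Opp} in general; see also \cite{BIKO}. The upper bound comes from \cite[Proposition~7.37]{Rou}. By Jennings' theorem \cite{Jen} it is at least $(p-1)\log_p|P|$, so it grows with $p$ and with $|P|$ even when $r$ is fixed.

Our main result is that the dimension is controlled by $r$ alone, although not linearly.

\begin{thm}[see Theorems~\ref{thm.upper} and~\ref{thm.lower}] \label{thm.intro}
Let $k$ be a field of characteristic $p$.
\begin{enumerate}
\item If $G$ is a finite group of $p$-rank $r$, then
\[ \dim\stmod kG\le\dim\Db{kG}\le 27^{\,r^4}. \]
\item Let $r\ge 320$ be a multiple of $8$, let $p\ge r^2/16+2$, and let $k$ be uncountable. There is a finite $p$-group $P$ of $p$-rank at most $r$ with
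\[ \dim\stmod kP\ge r^2/32 . \]
\end{enumerate}
\end{thm}

For example, the derived categories of the groups $\mathrm{GL}_m(\Z/p^j)$ in characteristic $p$ have dimension bounded in terms of $m$, uniformly in $p$ and $j$. Combining (1) with the lower bound in \eqref{eq.known} gives the following.

\begin{cor} \label{cor.intro}
For a class of blocks of finite groups, over arbitrary fields of positive characteristic, the following are equivalent:
\begin{enumerate}
\item the bounded derived categories have bounded dimension;
\item the stable module categories have bounded dimension;
\item the defect groups have bounded $p$-rank.
\end{enumerate}
\end{cor}

Upper bounds in terms of $r$ were known for special families. For abelian $p$-groups \cite{BO}, and for symmetric groups of degree less than $p^2$ \cite{BE}, even Auslander's representation dimension is at most $2r$. The representation dimension of a non-semisimple group algebra is at least $\dim\stmod kG+2$ by \cite{Rou2}. Theorem~\ref{thm.intro}(2) therefore shows that no linear bound in $r$ holds for representation dimension either. In particular both invariants can exceed the Krull dimension of $H^*(G,k)$, which is $r$, by an arbitrarily large factor.

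We do not determine the optimal function in Theorem~\ref{thm.intro}(1). Our methods give much smaller bounds in several cases (Theorem~\ref{thm.upper}). The bound is $3r-1$ when $p$ is odd and the elements of order $p$ of $P$ are central in $P$. It is quadratic for groups of exponent $p\ge5$ and class two. The groups in Theorem~\ref{thm.intro}(2) are of this kind, so for them the order of growth $r^2$ is exact.

The upper bound rests on a filtration of the group algebra in which an element has weight roughly inverse to its order. The defining relations of the associated graded algebra then have degrees comparable to the length of the filtration. This bounds the global dimension of an associated Auslander algebra. Such a filtration exists on $P$ when $p$ is large compared to $r$. For the remaining primes it exists on a subgroup of bounded index, and we pass to a wreath product.

Several ingredients are classical. The filtrations are of the type studied by Jennings, Lazard and Quillen \cite{Jen,Laz,Qui}. The algebra is a filtered form of Auslander's construction \cite{Aus}; compare \cite{KL}. The wreath product step is the tensor induction behind the Evens norm \cite{Eve}, and wreath products are also used in \cite{BE}. Passing to a well-behaved subgroup of bounded index has a cohomological precedent in Symonds' theorem \cite{Sym} that, for fixed $p$, the $p$-groups of bounded rank have finitely many cohomology rings.

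The lower bound comes from a relation between ghosts and cup products:

\begin{thm}[see Theorem~\ref{thm.cup}]
Let $m\ge1$, and let $k$ be an uncountable field of characteristic $p\ge 2m+2$. If some $m+1$ classes in $H^1(G,\F_p)$ have non-zero product, then $\dim\stmod kG\ge m$.
\end{thm}

Its proof uses Oppermann's method of generic fibres of lattices \cite{Opp2}. We apply it to Ol'shanskii's groups with small abelian subgroups \cite{Ols}.

The sections are arranged as follows. Section~\ref{sec.setup} axiomatizes the weight functions we need and constructs them. Section~\ref{sec.gldim} turns a weight function into an algebra of small global dimension. Section~\ref{sec.cup} treats cup products and ghosts. The main theorems are proved in Section~\ref{sec.main}.

% -----------------------------------------------------------------------------
\section{General setup}
\label{sec.setup}

Throughout, $k$ is a field of characteristic $p$, and modules over finite dimensional algebras are finite dimensional left modules. We write $[x,y]=x^{-1}y^{-1}xy$, and $\gamma_a(P)$ for the terms of the lower central series. For a $p$-group $P$, the subgroup generated by the $p$-th powers is $P^p$, and $\Omega_i(P)$ is the \emph{set} $\{x\in P\mid x^{p^i}=1\}$.

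\begin{set} \label{set.general}
Fix a finite $p$-group $N\ne1$, an integer $C$ with $1\le C<p$, and a function $\omega\colon N\to\mathbb{Q}_{>0}\cup\{\infty\}$ which is infinite exactly at $1$. We require:
\begin{enumerate}
\item $\omega(xy^{-1})\ge\min\{\omega(x),\omega(y)\}$ for all $x,y$;
\item $\omega([x,y])>\omega(x)+\omega(y)$ for all $x,y\ne1$;
\item $\omega(x^p)=p\,\omega(x)$ whenever $x^p\ne1$;
\item $1\le\omega(x)\le C$ whenever $x$ has order $p$.
\end{enumerate}
An element of order greater than $p$ has weight at most $C/p<1$. Hence $\Omega_1(N)=\{x\mid\omega(x)\ge1\}$ is a subgroup. We denote its order by $p^d$ and put
\[ g=(2C+1)d-1 . \]
\end{set}

All our upper bounds are instances of the next statement, whose proof is completed in Section~\ref{sec.main}.

\begin{thm} \label{thm.general}
Let $G$ be a finite group with Sylow $p$-subgroup $P$. Suppose that $P$ has a normal subgroup $N$ of index $n$ which is as in Setup~\ref{set.general}. Then
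\[ \dim\Db{kG}<n(ng+1). \]
In particular $\dim\Db{kG}\le g$ if $N=P$.
\end{thm}

We first record the structure which $\omega$ imposes on $N$. By (1) and (2), the sets $N_t=\{x\mid\omega(x)\ge t\}$ and $N_{t+}=\{x\mid\omega(x)>t\}$ are normal subgroups for $t>0$. By (2) and (3), the quotient $\g_t=N_t/N_{t+}$ is an $\F_p$-vector space. Let $\g=\bigoplus_t\g_t$.

\begin{lem} \label{lem.basis}
There are $y_1,\dots,y_d\in N$, of orders $q_1,\dots,q_d$, such that the classes of the elements $y_i^{p^j}$ with $1\le p^j<q_i$ form a basis of $\g$. Moreover
\[ q_1\cdots q_d=|N|,\qquad p\le q_i\,\omega(y_i)\le pC,\qquad |N:N^p|\le p^d . \]
\end{lem}

\begin{proof}
Let $x,y\in N_t$ and $H=\langle x,y\rangle$. The Hall--Petrescu formula \cite[III.9.4]{Hup} gives $(xy)^p\equiv x^py^p$ modulo $\gamma_2(H)^p\gamma_p(H)$. By (2) and (3) this subgroup lies in $N_{pt+}$. Thus $p$-th powers induce linear maps $\pi\colon\g_t\to\g_{pt}$.

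By (3), $\pi$ is injective on $\g_t$ for $t<1$, and it vanishes for $t\ge1$. So the nilpotent operator $\pi$ on $\g$ has a kernel of dimension $d$. Choose a homogeneous Jordan basis, and lift the generators of its $d$ chains to elements $y_i$. The last non-zero member of each chain has weight at least $1$, so it is represented by an element of order $p$. This gives the basis and, by (4), the bounds on $q_i\omega(y_i)$. Counting the basis gives $q_1\cdots q_d=|N|$.

Finally, the image of $N^p\cap N_t$ in $\g_t$ contains $\pi(\g_{t/p})$. Hence $|N^p|\ge|\pi(\g)|=|N|/p^d$.
\end{proof}

The rest of this section provides three sources of examples.

\begin{obs} \label{obs.exponent}
Let $N\ne 1$ have exponent $p$ and class $c$, where $2c-1<p$. Put $\omega(x)=2a-1$ for $x\in\gamma_a(N)\setminus\gamma_{a+1}(N)$. Since $[\gamma_a(N),\gamma_b(N)]\subseteq\gamma_{a+b}(N)$, Setup~\ref{set.general} holds with $C=2c-1$ and $p^d=|N|$.
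\end{obs}

Put $\epsilon=1$ if $p$ is odd, and $\epsilon=2$ if $p=2$. A $p$-group $N$ is called \emph{$p$-central} if $\Omega_\epsilon(N)$ lies in its centre.

\begin{prop} \label{prop.central}
Let $P$ be a $p$-group of $p$-rank $r\ge1$.
\begin{enumerate}
\item If $P$ is $p$-central, then it satisfies Setup~\ref{set.general} with $C=1$ and $d=r$.
\item In general $P$ has a non-trivial $p$-central normal subgroup. Its index is at most $p^{r(r-1)/2}$ if $p$ is odd, and at most $2^{(3r^2-r)/2}$ if $p=2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We recall the well-known argument that $P/\Omega_1(P)$ is again $p$-central, using induction on $|P|$. Let $x^{p^\epsilon}\in\Omega_1(P)$, let $y\in P$, and put $c=[x,y]=x^{-1}x^y$. We must show that $c^p=1$.

We may assume that $P$ is not cyclic. Then $x$ lies in a maximal subgroup, which is normal, so $H=\langle x,x^y\rangle$ is a proper subgroup. By induction $H/\Omega_1(H)$ is abelian. Thus $[H,H]$ is central and of exponent at most $p$. Since $p$ divides $\binom{p^\epsilon}{2}$, we obtain
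\[ c^{p^\epsilon}=x^{-p^\epsilon}(x^{p^\epsilon})^y=1 . \]
So $c$ is central, and $x^y=xc$ commutes with $x$. As $x^p\in\Omega_\epsilon(P)$ is central, $c^p=x^{-p}(x^p)^y=1$.

Iterating, we see that every $\Omega_i(P)$ is a normal subgroup with $p$-central quotient. In particular $[\Omega_{i+\epsilon}(P),P]\subseteq\Omega_i(P)$. For $x\neq1$ put $\omega(x)=p/\operatorname{ord}(x)$. Conditions (1), (3) and (4) of Setup~\ref{set.general} hold with $C=1$. Condition (2) holds because
\[ \omega([x,y])\ge p^\epsilon\max\{\omega(x),\omega(y)\}\quad\text{and}\quad p^\epsilon\ge3 . \]
Finally $\Omega_1(P)$ is the largest elementary abelian subgroup, so $d=r$.

(2) Let $E$ be maximal among the abelian normal subgroups of exponent at most $p^\epsilon$. Alperin's theorem \cite[III.12.1]{Hup} states that $\Omega_\epsilon(C_P(E))=E$. So $C_P(E)$ is $p$-central, and $P/C_P(E)$ is a $p$-subgroup of $\operatorname{Aut}(E)$.

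Its image in $\mathrm{GL}(E/E^p)$ has order at most $p^{r(r-1)/2}$. If $p$ is odd, then $E^p=1$ and we are done. If $p=2$, the kernel of $\operatorname{Aut}(E)\to\mathrm{GL}(E/E^2)$ has order at most $|\Hom(E,E^2)|\le2^{r^2}$.
\end{proof}

For large primes we use P.~Hall's theory of regular $p$-groups \cite[III.10]{Hup}. We need the following facts. A $p$-group with $|P:P^p|<p^p$ is regular, and quotients of regular groups are regular. In a regular group every $\Omega_i(P)$ is a subgroup, one has $|\Omega_1(P)|=|P:P^p|$, and $[x^{p^i},y]=1$ if and only if $[x,y]^{p^i}=1$.

\begin{prop} \label{prop.large}
Let $P$ be a $p$-group of $p$-rank $r\ge1$, and put $\rho=r(r+1)/2$. If $p$ is odd, then $|P:P^p|\le p^\rho$. If $p\ge3^\rho$, then $P$ satisfies Setup~\ref{set.general} with $C=3^{\rho-1}$ and $d\le\rho$.
\end{prop}

\begin{proof}
Let $p$ be odd, and let $N$ be the subgroup from Proposition~\ref{prop.central}(2). By Proposition~\ref{prop.central}(1) and Lemma~\ref{lem.basis},
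\[ |P:P^p|\le|P:N|\,|N:N^p|\le p^{r(r-1)/2}p^r=p^\rho . \]

Now let $p\ge3^\rho$. Then $p>\rho$, so $P$ is regular and $|\Omega_1(P)|\le p^\rho$. Put $Z_1=\Omega_1(P)$ and $Z_{a+1}=[Z_a,P]$, so that $Z_{\rho+1}=1$. If $x$ has order $p^{i+1}$, there is a unique $a\le\rho$ with $x^{p^i}\in Z_a\setminus Z_{a+1}$. Define
\[ \omega(x)=3^{a-1}p^{-i}. \]
Conditions (3) and (4) are clear.

We claim that, for $i\ge0$ and $1\le a\le\rho+1$,
\begin{equation}\label{eq.level}
\omega(x)\ge3^{a-1}p^{-i}\iff x^{p^i}\in Z_a .
\end{equation}
If $x$ has order $p^{i+1}$, this is the definition. If the order is smaller, both sides hold, since $\omega(x)\ge p^{1-i}\ge3^\rho p^{-i}$. If it is larger, both sides fail, since $\omega(x)\le3^{\rho-1}p^{-i-1}<p^{-i}$.

The elements satisfying \eqref{eq.level} form the preimage of $\Omega_i(P/Z_a)$, which is a subgroup by regularity. This proves condition (1).

Suppose that $\omega(x)=3^{a-1}p^{-i}$ as in the definition. Then $x^{p^i}$ is central modulo $Z_{a+1}$. Regularity of $P/Z_{a+1}$ gives $[x,y]^{p^i}\in Z_{a+1}$ for every $y$. By \eqref{eq.level} we get $\omega([x,y])\ge3\omega(x)$. By symmetry also $\omega([x,y])\ge3\omega(y)$, and condition (2) follows.
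\end{proof}

% -----------------------------------------------------------------------------
\section{Filtrations and global dimension}
\label{sec.gldim}

We assume Setup~\ref{set.general} and write $A=kN$. The aim of this section is the following result.

\begin{prop} \label{prop.auslander}
There is a finite dimensional $k$-algebra $\Lambda$, with orthogonal idempotents $e_0,\dots,e_{L-1}$ of sum $1$ whose span is a complement to $\rad\Lambda$, such that
\[ e_0\Lambda e_0\cong kN\qquad\text{and}\qquad\gldim\Lambda\le g . \]
\end{prop}

Choose an integer $\nu>0$ such that all finite values of $\nu\omega$ are integers. For $j\in\Z$, let $F_j\subseteq A$ be spanned by the products
\[ (z_1-1)\cdots(z_m-1)\qquad\text{with } m\ge0,\ z_i\in N\setminus\{1\},\ \textstyle\sum_i\nu\omega(z_i)\ge j . \]
This is a decreasing filtration with $F_iF_j\subseteq F_{i+j}$. We have $F_j=A$ for $j\le0$ and $F_1=\rad A$. Since $\rad A$ is nilpotent, $F_j=0$ for large $j$. Let $\gr A=\bigoplus_jF_j/F_{j+1}$.

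The next lemma is a case of the classical description of such graded algebras \cite{Jen,Laz,Qui}. Let $y_i$ and $q_i$ be as in Lemma~\ref{lem.basis}, and put $w_i=\nu\omega(y_i)$.

\begin{lem} \label{lem.graded}
We have $\gr A\cong k[x_1,\dots,x_d]/(x_1^{q_1},\dots,x_d^{q_d})$ with $\deg x_i=w_i$.
\end{lem}

\begin{proof}
For $y\in N_t$, let $\sigma(y)$ be the class of $y-1$ in degree $\nu t$. We use the identities
\begin{align*}
yz-1&=(y-1)+(z-1)+(y-1)(z-1),\\
(y-1)(z-1)-(z-1)(y-1)&=zy\,([y,z]-1),\\
(y-1)^p&=y^p-1 .
\end{align*}
The first shows that $\sigma$ defines an $\F_p$-linear map $\g\to\gr A$. Its image generates $\gr A$ by the definition of the filtration. The second, together with Setup~\ref{set.general}(2), shows that $\gr A$ is commutative. The third shows that $\sigma$ takes $\pi$ to the $p$-th power map.

By Lemma~\ref{lem.basis}, $\gr A$ is therefore generated by the elements $x_i=\sigma(y_i)$, and $x_i^{q_i}=0$. The resulting surjection from the truncated polynomial ring is bijective, because both sides have dimension $q_1\cdots q_d=|N|$.
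\end{proof}

Put $L=1+\sum_i(q_i-1)w_i$. Then $F_L=0$. By Lemma~\ref{lem.basis},
\begin{equation}\label{eq.balance}
q_iw_i\ge p\nu\quad\text{for all $i$},\qquad\text{and}\qquad L\le\sum_iq_iw_i\le dC\cdot p\nu .
\end{equation}
These inequalities are the reason for conditions (3) and (4) of Setup~\ref{set.general}. They force the resolution of $k$ to leave the range of degrees $[0,L)$ quickly.

For $a\ge0$, write $A(-a)$ for the module $A$ with the filtration $F_jA(-a)=F_{j-a}$. Filter $k$ by $F_jk=k$ for $j\le0$ and $F_1k=0$.

\begin{lem} \label{lem.resolution}
The trivial module has a resolution $R_\bullet\to k$ by filtered maps with the following properties.
\begin{enumerate}
\item For each $j$, the complex $F_jR_\bullet$ is a resolution of $F_jk$.
\item Each $R_m$ is a finite sum of modules $A(-a)$ with $a\ge0$.
\item If $m\ge g$, then $a\ge L$ for all summands $A(-a)$ of $R_m$.
\end{enumerate}
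\end{lem}

\begin{proof}
Let $K$ be a module with a finite filtration. Lifting homogeneous generators of $\gr K$ gives a filtered map $u\colon\bigoplus A(-a)\to K$ which is surjective on every $F_j$. Its kernel, with the induced filtration, has associated graded module $\ker(\gr u)$. Iterating, we lift the minimal graded resolution of $k$ over $\gr A$ to a resolution satisfying (1) and (2).

By Lemma~\ref{lem.graded}, the minimal resolution is the tensor product of the periodic resolutions of $k$ over the algebras $k[x_i]/(x_i^{q_i})$. Its generators in homological degree $m$ are indexed by the tuples $(m_1,\dots,m_d)$ of non-negative integers with sum $m$. The degree $a$ of such a generator satisfies
\[ a\ge\sum_i\lfloor m_i/2\rfloor\,q_iw_i\ge p\nu\sum_i\lfloor m_i/2\rfloor . \]
If $a<L$, then \eqref{eq.balance} gives $\sum_i\lfloor m_i/2\rfloor\le dC-1$. Hence $m\le d+2(dC-1)=g-1$.
\end{proof}

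\begin{proof}[Proof of Proposition~\ref{prop.auslander}]
Define $\Lambda=\bigoplus_{0\le i,j<L}e_j\Lambda e_i$ by
\[ e_j\Lambda e_i=F_{j-i}/F_{L-i} . \]
The multiplication $e_l\Lambda e_j\times e_j\Lambda e_i\to e_l\Lambda e_i$ is induced by that of $A$. It is well defined, because $F_{L-j}F_{j-i}$ and $F_{l-j}F_{L-i}$ lie in $F_{L-i}$. Clearly $e_0\Lambda e_0=A$.

Each $e_i\Lambda e_i=A/F_{L-i}$ is local with residue field $k$. For $i\ne j$, the product $e_i\Lambda e_j\Lambda e_i$ lies in the image of $F_{|i-j|}\subseteq\rad A$. So the $e_i$ span a complement to the radical. Let $S_0,\dots,S_{L-1}$ be the corresponding one-dimensional simple modules.

Fix $i$ with $0\le i<L$. A filtered $A$-module $K$ gives a $\Lambda$-module
\[ \Theta_i(K)=\bigoplus_{0\le j<L}F_{j-i}K/F_{L-i}K . \]
Directly from the definitions, $\Theta_i(A(-a))=\Lambda e_{i+a}$ if $i+a<L$, and $\Theta_i(A(-a))=0$ otherwise.

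By Lemma~\ref{lem.resolution}(1), the complex $\Theta_i(R_\bullet)$ is thus a projective resolution of $\Delta_i=\Theta_i(k)$. By Lemma~\ref{lem.resolution}(3), it vanishes in degrees $m\ge g$. So $\Delta_i$ has projective dimension at most $g-1$.

The space $e_j\Delta_i$ is $k$ for $j\le i$ and zero for $j>i$. With $\Delta_{-1}=0$, we have exact sequences
\[ 0\to\Delta_{i-1}\to\Delta_i\to S_i\to0 . \]
Hence all simple $\Lambda$-modules have projective dimension at most $g$.
\end{proof}

% -----------------------------------------------------------------------------
\section{Cup products and ghosts}
\label{sec.cup}

A morphism $f$ in a triangulated category is a \emph{$T$-ghost} if $\Hom(T[i],f)=0$ for all $i\in\Z$. The Ghost Lemma \cite[Lemma~4.11]{Rou} states that if $X\in\thick{m}{T}$, then every composite of $m$ such ghosts starting at $X$ is zero.

\begin{thm} \label{thm.cup}
Let $G$ be a finite group, let $m\ge1$, and let $k$ be an uncountable field of characteristic $p\ge2m+2$. If $\chi_0,\dots,\chi_m\in H^1(G,\F_p)$ have non-zero product, then $\dim\stmod kG\ge m$.
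\end{thm}

\begin{proof}
We regard the $\chi_i$ as homomorphisms $G\to\F_p$. Put $\exp(v)=\sum_{j<p}v^j/j!$. On an ideal $I$ of a commutative $k$-algebra with $I^p=0$, this function takes sums to products.

Let $S=k[t_1,\dots,t_m]$ and $\lambda=\chi_0+\sum_it_i\chi_i\colon G\to S$. We make
\[ \M=S[x]/(x^{m+1}) \]
into an $SG$-module, free over $S$, by letting $y\in G$ act as $\exp(\lambda(y)x)$. Given a $kG$-module $T$, we shall find a fibre of $\M$ which does not lie in $\thick{m}{T}\subseteq\stmod kG$.

\emph{Step 1: choice of the fibre.} Let $T_\bullet$ be a complete resolution of $T$ by finitely generated projectives. Then $H=\Hom_{kG}(T_\bullet,\M)$ is a complex of finitely generated projective $S$-modules. Each of its countably many cohomology modules is free outside a hypersurface. As $k$ is uncountable, there is a point $a\in k^m$ at which all of them are free.

Localize $H$ at $a$, and denote its cycles and boundaries by $Z^j$ and $B^j$. For $i\ge1$ we have
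\[ \Tor_i(B^j,-)\cong\Tor_i(Z^j,-)\cong\Tor_{i+1}(B^{j+1},-). \]
The local ring has finite global dimension, so all $B^j$ and $Z^j$ are free, and the localized complex splits. Therefore the functors
\begin{equation}\label{eq.exact}
E\longmapsto\widehat{\Ext}{}^j_{kG}(T,\M\otimes_SE)=H^j(H\otimes_SE)
\end{equation}
are exact on finite length $S$-modules $E$ supported at $a$. Let $M=k[x]/(x^{m+1})$ be the fibre of $\M$ at $a$, and put $\lambda_a=\chi_0+\sum_ia_i\chi_i$.

\emph{Step 2: the ghosts.} Let $E_i=k[\varepsilon]/(\varepsilon^2)$, where $t_i$ acts as $a_i+\varepsilon$ and $t_j$ acts as $a_j$ for $j\ne i$. Then $\M\otimes_SE_i$ is an extension of $M$ by $M$. Let $\xi_i\colon M\to M[1]$ be its class in $\stmod kG$. Exactness of \eqref{eq.exact} says that $\xi_i$ is a $T$-ghost.

An element $y\in G$ acts on $\M\otimes_SE_i$ by $\exp(\lambda_a(y)x)\,(1+\varepsilon\chi_i(y)x)$. So, up to sign, $\xi_i$ is the class $\chi_i\otimes x$ in $H^1(G,\End_kM)$. Put $c=\chi_1\cdots\chi_m$. The composite of the $\xi_i$ is then, up to sign, the image of $c$ under the map
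\[ H^m(G,k)\to H^m(G,\End_kM)=\widehat{\Ext}{}^m_{kG}(M,M) \]
induced by $1\mapsto x^m$. By the Ghost Lemma it remains to prove that this image is non-zero.

\emph{Step 3: the composite does not vanish.} For $n\le p$, let $J_n=k[u]/(u^n)$, with $y\in G$ acting as $\exp(\lambda_a(y)u)$.

Let $u$ act on $\End_kM$ by commutator with $x$. Left and right multiplication by $x$ commute, and they generate an ideal whose $(2m+1)$-st power is zero. Hence $u^{2m+1}=0$ on $\End_kM$, and $y$ acts there as $\exp(\lambda_a(y)u)$.

The module $J_{2m+1}$ is injective over $k[u]/(u^{2m+1})$, and $u$ kills the non-zero element $x^m$. So there is a $k[u]$-linear, and hence $G$-linear, map $\End_kM\to J_{2m+1}$ which sends $x^m$ to $u^{2m}$. It suffices to show that $c$ has non-zero image under the socle inclusion $k\to J_{2m+1}$.

Suppose that this image is zero. Then $c=\delta b$ for some $b\in H^{m-1}(G,J_{2m})$, where $\delta\in\Ext^1_{kG}(J_{2m},k)$ is the class of
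\[ 0\to k\to J_{2m+1}\to J_{2m}\to0 . \]
Since $2m+2\le p$, we also have the extension
\[ 0\to J_2\to J_{2m+2}\to J_{2m}\to0, \]
and its pushout along $J_2\to k$ is $\delta$. The extension $0\to k\to J_2\to k\to0$ has class $\lambda_a$, so $\lambda_a\delta=0$. It follows that $\lambda_ac=0$.

But $p$ is odd, so $\chi_i^2=0$ for all $i$. Hence $\lambda_ac=\chi_0\chi_1\cdots\chi_m\ne0$, a contradiction.
\end{proof}

We now need groups of small $p$-rank with long non-zero products of classes of degree one. The construction, and the count which bounds the $p$-rank, are due to Ol'shanskii \cite{Ols}.

\begin{prop} \label{prop.groups}
Let $z\ge160$ be a multiple of $4$, let $m=z^2/8$, and let $p>z+1$. There is a group $P$ of exponent $p$, class two and $p$-rank at most $2z$, with $m+1$ classes in $H^1(P,\F_p)$ whose product is non-zero.
\end{prop}

\begin{proof}
Put $h=z^2/2=4m$ and $V=\F_p^h$. Choose alternating forms $\beta_1,\dots,\beta_z$ on $V$ independently and uniformly at random. They all vanish on a given subspace of dimension $s=z+1$ with probability $p^{-zs(s-1)/2}=p^{-sh}$. There are fewer than $p^{sh}$ such subspaces. So we can fix forms with no common isotropic subspace of dimension $z+1$.

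Choose a bilinear map $b\colon\Z^h\times\Z^h\to\Z^z$ such that $b(v,v')-b(v',v)$ reduces to $(\beta_j(v,v'))_j$ modulo $p$. Let $\Pi$ be the set $\Z^h\times\Z^z$ with the group law
\[ (v,w)(v',w')=(v+v',\,w+w'+b(v,v')). \]
Let $P$ be the quotient $\F_p^h\times\F_p^z$ obtained by reducing modulo $p$. It has exponent $p$ and class two. The image in $V$ of an abelian subgroup of $P$ is isotropic for all $\beta_j$. So the $p$-rank of $P$ is at most $2z$.

Consider the spectral sequence, with coefficients in $\F_p$, of the central extension $\Z^z\to\Pi\to\Z^h$:
\[ E_2^{i,j}=\textstyle\bigwedge^iV^*\otimes\bigwedge^j\F_p^z\ \Longrightarrow\ H^{i+j}(\Pi,\F_p). \]
The standard basis of $E_2^{0,1}$ transgresses to the classes $\pm\beta_j$. Hence the bottom row of $E_3$ is
\[ B=\textstyle\bigwedge V^*/(\beta_1,\dots,\beta_z). \]

Let $\alpha\in\Z$ be a primitive root modulo $p$. The endomorphism $(v,w)\mapsto(\alpha v,\alpha^2w)$ of $\Pi$ acts on $E_n^{i,j}$ by $\alpha^{i+2j}$. The scalars on the source and the target of $d_n$ differ by a factor $\alpha^{n-2}$. For $3\le n\le z+1$ this factor is not $1$, so $d_n=0$. For $n>z+1$ the differential vanishes because there are only $z+1$ rows. Thus $B$ embeds in $H^*(\Pi,\F_p)$.

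The subalgebra $U$ of $\bigwedge V^*$ generated by the $\beta_j$ is commutative and local. Since $\beta_j^{h/2+1}=0$, we have $\dim U\le(h/2+1)^z\le h^z$. By Nakayama's Lemma, $\bigwedge V^*$ is generated over $U$ by $\dim B$ elements. Therefore
\[ \dim B\ge2^hh^{-z}. \]
If $B$ vanished in all degrees greater than $m=h/4$, then Hoeffding's inequality for the binomial distribution would give
\[ \dim B\le\sum_{i\le h/4}\binom hi\le2^he^{-h/8}. \]
Together these imply $h/8\le z\ln h$, that is, $z/16\le\ln(z^2/2)$. This is false for $z\ge160$.

As $B$ is generated in degree one, some $m+1$ elements of $V^*$ have non-zero product in $B$, and so in $H^*(\Pi,\F_p)$. The map $\Pi\to V$ factors through $P$. Hence their product in $H^*(P,\F_p)$ is non-zero.
\end{proof}

% -----------------------------------------------------------------------------
\section{Main results}
\label{sec.main}

If $\Phi\colon\T\to\T'$ is an exact functor and every object of $\T'$ is a summand of an object in its image, then $\dim\T'\le\dim\T$. We use this repeatedly. For instance, $\stmod kG$ is a Verdier quotient of $\Db{kG}$, which gives the middle inequality of \eqref{eq.known}.

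\begin{lem} \label{lem.subgroup}
If $H$ is a subgroup of a finite group $G$, then $\dim\Db{kH}\le\dim\Db{kG}$. Equality holds if $p$ does not divide $|G:H|$.
\end{lem}

\begin{proof}
Every complex over $kH$ is a summand of the restriction of its induction. If $p\nmid|G:H|$, every complex over $kG$ is a summand of the induction of its restriction.
\end{proof}

The next lemma lets us cross an extension of bounded index, even though that index is divisible by $p$.

\begin{lem} \label{lem.wreath}
Let $N$ be as in Setup~\ref{set.general}, let $Q$ be a group of order $n$, and let $W=N^{n}\rtimes Q$ be the regular wreath product. Then $\dim\Db{kW}<n(ng+1)$.
\end{lem}

\begin{proof}
Take $\Lambda$ from Proposition~\ref{prop.auslander}, and let $S\cong k^L$ be the span of the idempotents $e_i$. The group $Q$ permutes the factors of $\Lambda'=\Lambda^{\otimes n}$ and of $S'=S^{\otimes n}$. Form the skew group algebras
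\[ \Gamma=\Lambda'\rtimes Q\ \supseteq\ \Gamma_0=S'\rtimes Q . \]
For $e=e_0^{\otimes n}$ we have $e\Gamma e\cong kW$. Multiplication by $e$ is an exact functor $\Db{\Gamma}\to\Db{kW}$. It is essentially surjective, as one sees by applying $\Gamma e\otimes_{kW}-$ termwise to a complex. So it is enough to bound $\dim\Db{\Gamma}$.

The algebra $\Gamma_0$ is Morita equivalent to a product of group algebras of subgroups of $Q$, namely of stabilizers of primitive idempotents of $S'$. Its Loewy length is therefore at most $n$. Filtering a complex by the powers of the radical gives
\begin{equation}\label{eq.loewy}
\Db{\Gamma_0}=\thick{n}{\Gamma_0/\rad\Gamma_0}.
\end{equation}

Since $\Lambda/\rad\Lambda\cong S$, the minimal projective bimodule resolution of $\Lambda$ has length $\gldim\Lambda\le g$; see \cite[1.5]{Hap}. Its terms have the form $\Lambda\otimes_SU_j\otimes_S\Lambda$, for finite dimensional $S$-bimodules $U_j$.

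The $n$-th tensor power of this resolution is a projective bimodule resolution $X_\bullet\to\Lambda'$ of length at most $ng$. The group $Q$ acts on it by permuting the factors, with Koszul signs. Equivariantly for this action,
\[ X_m=\Lambda'\otimes_{S'}Y_m\otimes_{S'}\Lambda', \]
where $Y_m$ is the part of degree $m$ in $(\bigoplus_jU_j)^{\otimes n}$.

Let $M$ be a bounded complex of $\Gamma$-modules. With the diagonal action of $Q$, the tensor product $X_\bullet\otimes_{\Lambda'}M$ is a double complex of $\Gamma$-modules. The augmented complex $X_\bullet\to\Lambda'$ is contractible as a complex of right $\Lambda'$-modules. So the total complex is quasi-isomorphic to $M$.

This expresses $M$ as an iterated extension of shifts of the $ng+1$ complexes
\[ X_m\otimes_{\Lambda'}M\;\cong\;\Gamma\otimes_{\Gamma_0}(Y_m\otimes_{S'}M),\qquad 0\le m\le ng . \]
Here $Y_m\otimes_{S'}M$ is a complex of $\Gamma_0$-modules via the diagonal action. The functor $\Gamma\otimes_{\Gamma_0}-=\Lambda'\otimes_{S'}-$ is exact, because $S'$ is semisimple. By \eqref{eq.loewy}, each of these complexes lies in $\thick{n}{T}$, where $T=\Gamma\otimes_{\Gamma_0}(\Gamma_0/\rad\Gamma_0)$. Hence $M\in\thick{n(ng+1)}{T}$.
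\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.general}]
By the Kaloujnine--Krasner theorem \cite[I.15.9]{Hup}, $P$ embeds in the regular wreath product $W$ of $N$ by $P/N$. Lemmas~\ref{lem.subgroup} and~\ref{lem.wreath} give
\[ \dim\Db{kG}=\dim\Db{kP}\le\dim\Db{kW}<n(ng+1). \qedhere \]
\end{proof}

We can now state the upper bound in its precise form.

\begin{thm} \label{thm.upper}
Let $G$ be a finite group of $p$-rank $r\ge1$, with Sylow $p$-subgroup $P$. Put $\rho=r(r+1)/2$ and $\delta=\dim\Db{kG}$.
\begin{enumerate}
\item If $P$ is $p$-central, then $\delta\le3r-1$.
\item If $p$ is odd and $P$ has exponent $p$ and class $c$, where $2c-1<p$, then $\delta<(4c-1)\rho$.
\item If $p\ge3^\rho$, then $\delta<\rho\,3^\rho$.
\item If $p$ is odd, then $\delta<3r\,p^{r(r-1)}$. If $p=2$, then $\delta<3r\,2^{3r^2-r}$.
\item In all cases $\delta\le27^{\,r^4}$.
\end{enumerate}
\end{thm}

\begin{proof}
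For (1), (2) and (3) we apply Theorem~\ref{thm.general} with $N=P$. The weight functions come from Proposition~\ref{prop.central}(1), Observation~\ref{obs.exponent} and Proposition~\ref{prop.large}, respectively. In (2) we also use that $|P|=|P:P^p|\le p^\rho$, by Proposition~\ref{prop.large}.

For (4), take $N$ from Proposition~\ref{prop.central}(2). Then $g\le3r-1$, so
\[ \delta<n(ng+1)\le3rn^2 . \]
Now insert the bounds on the index $n$.

For (5), note that $3r\le3^r$. If $p=2$, then (4) gives $\delta<3^{3r^2}$. If $p$ is odd and $p<3^\rho$, then (4) gives
\[ \delta<3^{\,r+\rho r(r-1)}=3^{\,r+(r^4-r^2)/2}. \]
If $p\ge3^\rho$, then (3) gives $\delta<3^{2\rho}$. In each case the exponent is at most $3r^4$.
\end{proof}

If $r=0$, then $kG$ is semisimple and $\delta=0$. This completes the proof of Theorem~\ref{thm.intro}(1). The second part follows from the results of Section~\ref{sec.cup}.

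\begin{thm} \label{thm.lower}
Let $r\ge320$ be a multiple of $8$, and let $k$ be an uncountable field of characteristic $p\ge r^2/16+2$. There is a $p$-group $P$ of $p$-rank at most $r$ such that
\[ r^2/32\;\le\;\dim\stmod kP\;\le\;\dim\Db{kP}\;<\;7r(r+1)/2 . \]
\end{thm}

\begin{proof}
Take the group of Proposition~\ref{prop.groups} for $z=r/2$. Then $m=r^2/32$ and $p\ge2m+2$, so Theorem~\ref{thm.cup} gives the lower bound. The upper bound is Theorem~\ref{thm.upper}(2) with $c=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.intro}]
Let $B$ be a block with defect group $D$. Then $B$ is a summand of $B\otimes_{kD}B$ as a $B$-bimodule, and $kD$ is a summand of $B$ as a $kD$-bimodule; see \cite[Chapter~6]{Lin}. Induction and restriction between $B$ and $kD$ are exact and preserve projectives. As in Lemma~\ref{lem.subgroup}, the derived categories of $B$ and $kD$ therefore have the same dimension, and so do their stable categories.

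If $D$ has $p$-rank $r$, then \eqref{eq.known} and Theorem~\ref{thm.intro}(1) give
\[ r-1\le\dim\stmod B\le\dim\Db{B}\le27^{\,r^4}. \qedhere \]
\end{proof}

Our last statement translates both bounds into the language of perfect ghosts. A morphism $f$ is a \emph{covariant $T$-ghost} if $\Hom(f,T[i])=0$ for all $i\in\Z$. By the converse of the Ghost Lemma \cite[Theorem~24]{OS}, one has $\Db{kG}=\thick{n}{T}$ if and only if every composite of $n$ covariant $T$-ghosts between perfect complexes is zero. Theorems~\ref{thm.upper} and~\ref{thm.lower} thus yield the following.

\begin{cor}
For every finite group $G$ of $p$-rank $r$ there is $T\in\Db{kG}$ such that every composite of $27^{\,r^4}+1$ covariant $T$-ghosts between perfect complexes is zero. For the groups $P$ of Theorem~\ref{thm.lower}, every $T\in\Db{kP}$ admits a non-zero composite of $r^2/32$ covariant $T$-ghosts between perfect complexes.
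\end{cor}

% =============================================================================
\end{document}
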